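\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\jr}{\llbracket\rho\rrbracket}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}

\title{The $t^2$ law, up to logarithms, for the viscous Rayleigh-Taylor instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

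\begin{document}
\maketitle

\begin{abstract}
We study the long-time nonlinear motion of two incompressible fluids in the plane, with a common fixed viscosity and no surface tension, released from rest with the heavier fluid on top. Experiments indicate that the layer in which they mix thickens like $t^2$. We construct an arbitrarily small, smooth perturbation of the flat interface and a single global Navier-Stokes solution whose horizontally averaged mixing width lies between multiples of $t^2/(\log t)^5$ and $t^2$ at all large times. For finite-energy perturbations we show that bubbles and spikes penetrate a distance at least $ct^2/(\log t)^2$. This holds at all large times for a dense set of data in $H^m$, and along a sequence of times for generic data. The main step is to prove, with constants independent of the viscosity, that a long wave obeys linear theory until its amplitude is a fixed fraction of its wavelength, although shorter waves are far more unstable. Periodic perturbations, by contrast, mix at most linearly in time.
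\end{abstract}

\section{Formulation of the problem}

\subsection{Formulation in Eulerian coordinates}

Two immiscible, incompressible fluids with densities $\rho_+>\rho_->0$ and a common viscosity $\mu>0$ fill a domain $\Omega$ of infinite depth. In the non-periodic case $\Omega=\R^2$, and in the periodic case $\Omega=(\R/L\mathbb{Z})\times\R$. Points are written $(x,y)$, and gravity is $-ge_2$ with $g>0$. We set
\[
 \jr=\rho_+-\rho_-,\qquad A=\frac{\rho_+-\rho_-}{\rho_++\rho_-},
\]
so that $A$ is the Atwood number. The density, velocity and pressure satisfy
\begin{equation}\label{ns}
\begin{cases}
 \dt\rho+\diverge(\rho u)=0,\qquad \diverge u=0,\\
 \rho\dot u-\mu\Delta u+\nabla p=-g\rho e_2,
\end{cases}
\qquad \dot u:=\dt u+u\cdot\nabla u.
\end{equation}
Posed on all of $\Omega$, these equations include the continuity of velocity and normal stress across the interface. There is no surface tension.

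The Rayleigh-Taylor steady state has $u=0$ and $\rho=\rho_0(y)$, where $\rho_0=\rho_\pm$ for $\pm y>0$. We displace its interface and release the fluids from rest:
\begin{equation}\label{data}
 \rho(x,y,0)=\rho_0(y-\eta_0(x)),\qquad u(x,y,0)=0.
\end{equation}
Write $\theta=\rho-\rho_0$ and $\norm{\cdot}_r$ for the $L^r$ norm. Since $\abs{\int\theta(0)\varphi}\le\jr\int\abs{\eta_0}\sup_y\abs{\varphi}\,dx$ and $\dt\theta=-\diverge(\rho u)$, we have
\begin{equation}\label{theta}
 \norm{\theta(t)}_{H^{-1}}\le C\norm{\eta_0}_2+\rho_+\int_0^t\norm{u}_2 .
\end{equation}

For $\eta_0\in H^2$, a \emph{solution} on $[0,T]$ is a pair $(\rho,u)$ with the following properties. The density takes the values $\rho_\pm$ and is weak-$*$ continuous in time. The velocity satisfies $u\in L^2H^1$ and $\dt u,\,u\cdot\nabla u\in L^2L^2$, where the first space refers to time. The first line of \eqref{ns} and \eqref{data} hold, and for almost every $t$
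\begin{equation}\label{N}
 \mathcal N(\rho,u):=\rho\dot u-\mu\Delta u+g(\rho-\rho_0)e_2\in H^{-1}
\end{equation}
annihilates all divergence-free fields in $H^1(\Omega)$. We write duality pairings as integrals. Section \ref{arb} shows that there is exactly one solution and that it is global.

\subsection{Measures of growth}

Let $\phi=(\rho-\rho_-)/\jr$ be the indicator function of the heavy fluid. We denote horizontal averages by
\[
 \av{f}_R=\frac1{2R}\int_{-R}^Rf\,dx,\qquad \av{f}=\lim_{R\to\infty}\av{f}_R .
\]
When $\av{\phi}$ exists, the standard \emph{mixing width} \cite{AS} is
\begin{equation}
 W(t)=\int_\R\av{\phi}(1-\av{\phi})\,dy .
\end{equation}
For decaying perturbations we use instead the \emph{penetration depth}
\begin{equation}
 h(t)=\min\Big\{\esssup_{\{\rho(t)=\rho_-\}}y,\ \esssup_{\{\rho(t)=\rho_+\}}(-y)\Big\}.
\end{equation}
It is the smaller of the distances reached by the rising light fluid (the bubbles) and the falling heavy fluid (the spikes).

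One of our initial interfaces will be bounded but neither periodic nor decaying. For such data, a \emph{solution of finite energy per unit length} is a distributional solution of \eqref{ns}--\eqref{data} in conservation form, with $\rho\in\{\rho_-,\rho_+\}$ and
\begin{equation}\label{perlength}
 \sup_{R\ge1}\int_0^T\!\!\int_\R\av{\abs{u}^2+\abs{\nabla u}^2}_R\,dy\,dt<\infty\quad\text{for all }T.
\end{equation}

\subsection{Reformulation in flattened coordinates}\label{flat}

While the interface is a graph, we straighten a family of material curves by the map $\Phi(x,z,t)=(x,z+\zeta(x,z,t))$, without following particles along the curves. The interface is the graph of $\eta=\zeta(\cdot,0,\cdot)$. Put
\[
 b=\nabla\zeta,\quad J=1+\partial_z\zeta,\quad M=J^{-1}\nabla\Phi,\quad B=J(\nabla\Phi)^{-1}(\nabla\Phi)^{-T},
\]
and define $w$ by $u\circ\Phi=Mw$. By the Piola identity, $\diverge u=0$ is equivalent to $\diverge w=0$. The curves $z=\text{const}$ are material exactly when $\dt\zeta=w_2$. In that case $\rho\circ\Phi=\rho_0(z)$, and the material derivative is $\dt+J^{-1}w_1\partial_x$. No $z$ derivative occurs in it.

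We test the momentum equation with a compactly supported, divergence-free field $v$ and write $v\circ\Phi=M\tilde w$. The gravity term becomes
\[
 -g\int\rho v_2=-g\int\rho\diverge(yv)=g\jr\int\eta\,\tilde w_2(x,0)\,dx .
\]
Changing variables in the other terms gives the system
\begin{equation}\label{flatsys}
\begin{cases}
 \dt\zeta=w_2,\qquad\diverge w=0,\\
 \rho_0\dt w-\mu\Delta w+\nabla q=g\jr\,\eta\,\delta_0(z)e_2+F+\sqrt\mu\,\partial_lG_l ,
\end{cases}
\end{equation}
where repeated indices are summed and
\begin{align*}
 F&=\rho_0\dt w-\rho_0JM^T(\dt+J^{-1}w_1\partial_x)(Mw)-\mu B_{jl}(\partial_lM)^T\partial_j(Mw),\\
 G_l&=\sqrt\mu\left(B_{jl}M^T\partial_j(Mw)-\partial_lw\right).
\end{align*}
Only the structure of $F$ and $G$ matters. Up to coefficients that are polynomials in $b$ and $1/J$, they are finite sums of products of the types
\begin{equation}\label{types}
\begin{split}
 F:&\quad \rho_0\,b\,\dt w,\quad\rho_0\,w\,\dt b,\quad\rho_0\,w\,\partial_xw,\quad\rho_0\,w\,w\,\partial_xb,\quad\mu\,\nabla b\,\nabla w,\quad\mu\,w\,\nabla b\,\nabla b,\\
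 G:&\quad\sqrt\mu\,b\,\nabla w,\quad\sqrt\mu\,w\,\nabla b .
\end{split}
\end{equation}

\subsection{Linearization around the steady state}

Dropping $F$ and $G$ from \eqref{flatsys} gives the linearized problem, in which horizontal frequencies decouple. We write
\[
 \eta_0(x)=\int e^{ikx}\hat\eta_0(k)\,dk,
\]
where $dk$ is Lebesgue measure in the non-periodic case and counting measure on $(2\pi/L)\mathbb Z$ in the periodic case. The linearized interface is then
\[
 \eta_\lin(x,t)=\int e^{ikx}E(k,t)\hat\eta_0(k)\,dk .
\]
Lemma \ref{growth} shows that $E$ is even in $k$, and that each $k\ne0$ has a growth rate $\lambda(k)$ with
\begin{equation}\label{Ebound}
 0<\lambda(k)\le\sqrt{Ag\abs k},\qquad \tfrac12e^{\lambda(k)t}\le E(k,t)\le e^{\lambda(k)t}.
\end{equation}

\section{Main results and discussion}

Guo and Tice \cite{GT} showed, for compressible fluids in a slab, that viscosity makes the linear growth rate bounded, and that its supremum $\Lambda$ controls every solution of the linearized problem. Such a bound is the starting point for proofs of nonlinear instability; see \cite{JTW,WT}, and \cite{HG,PS} for related models. These results follow a perturbation until it reaches a small, fixed size.

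The central physical question is what happens afterwards. In deep, effectively incompressible fluids the mixing layer is observed to grow in proportion to $Agt^2$ \cite{Sh,Yo}. Kalinin, Menon and Wu \cite{KMW} proved upper bounds of this order for a miscible, inviscid model. Quadratic growth has been exhibited for the Euler equations, by non-unique weak solutions built with convex integration \cite{GKS,GK}. We know of no earlier superlinear lower bound as $t\to\infty$ for a small perturbation at fixed viscosity. Theorems \ref{finite} and \ref{mixing} below, our main results, give such bounds with the exponent $2$.

The mechanism goes back to a heuristic argument of Birkhoff \cite{Bi}, developed by Dimonte \cite{Di}. A wave of small wavenumber $\kappa$ and amplitude $a$ should grow at the rate $\sqrt{Ag\kappa}$ until its height is comparable to its length, as in the experiments of Lewis \cite{Le}. At that time its height is of order $Agt^2/\log^2(\kappa a)$. The difficulty is that $\sqrt{Ag\kappa}$ is much smaller than $\Lambda$. In the relevant regime $a$ is a negative power of $t$, while errors may be amplified by $e^{\Lambda t}$. Hence no expansion of fixed order in the manner of \cite{Gr} can close. The growing wave also carries a thin shear layer, which is itself unstable. Our first result justifies the heuristic nevertheless.

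\begin{thm}[Proved in Section \ref{longproof}]\label{long}
There are $c_0,C_0>0$, depending only on $\rho_\pm$, with the following property. Let $\kappa>0$ satisfy $\mu\kappa^{3/2}\le c_0\sqrt{Ag}$. In the periodic or non-periodic case, let $\eta_0$ be real, with $\hat\eta_0$ bounded and supported in the band $\frac9{10}\kappa\le\abs k\le\kappa$. Then $\lambda(k)\ge\frac9{10}\sqrt{Ag\kappa}$ on this band. As long as
\[
 \fa(t):=\kappa\int e^{\lambda(k)t}\abs{\hat\eta_0(k)}\,dk\le c_0,
\]
the solution of \eqref{ns}--\eqref{data} has density $\rho=\rho_0(y-\eta(x,t))$, and
\begin{equation}
 \kappa\norm{(\eta-\eta_\lin)(t)}_\infty+\norm{\partial_x(\eta-\eta_\lin)(t)}_\infty\le C_0\,\fa(t)^2 .
\end{equation}
\end{thm}

A single wave gives information only until it saturates. To obtain growth at all large times we place infinitely many waves side by side and let them saturate in turn. From now on $\rho_\pm$, $g$ and $\mu$ are arbitrary but fixed.

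\begin{thm}[Proved in Section \ref{finiteproof}]\label{finite}
There is $\alpha>0$, depending only on $\rho_\pm$, such that the following hold in the non-periodic case for every integer $m\ge2$.
\begin{enumerate}
\item Let $K$ be a countable union of compact subsets of $H^m(\R)$, and let $\ep>0$. There is $\xi\in H^\infty(\R)$ with $\norm\xi_{H^m}\le\ep$ such that, for every $\eta_0\in\xi+K$, the solution of \eqref{ns}--\eqref{data} satisfies
\begin{equation}\label{hbound}
 h(t)>\alpha\,\frac{Agt^2}{(\log t)^2}
\end{equation}
for all sufficiently large $t$. In particular, such data are dense in $H^m(\R)$.
\item For all $\eta_0$ in a dense $G_\delta$ subset of $H^m(\R)$, inequality \eqref{hbound} holds along a sequence of times tending to infinity.
\end{enumerate}
\end{thm}

The set $K$ can be chosen to contain all Schwartz functions, or to have full measure for any given Borel probability measure on $H^m(\R)$. Thus one small perturbation $\xi$ produces \eqref{hbound} no matter which rapidly decaying interface it is added to.

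Arbitrarily long waves are needed for such growth of the mixing width, as the second bound in the next result shows. The proof is the energy and interpolation argument of \cite{KMW}, adapted to \eqref{ns}.

\begin{prop}[Proved in Section \ref{upperproof}]\label{upper}
Every solution of period $L$ satisfies
\begin{equation}
 \sqrt{W(t)}\le\norm{\eta_0}_\infty^{1/2}+\min\left\{t\sqrt{\frac{Ag}{6(1-A)}},\ L\sqrt{\frac{g\jr t}{\mu}}\right\}.
\end{equation}
\end{prop}

Without periodicity, the exponent in the first bound is attained by a single solution.

\begin{thm}[Proved in Section \ref{mixingproof}]\label{mixing}
Let $m\in\mathbb N$ and $\ep>0$. There are $\eta_0\in C_b^\infty(\R)$ with $\norm{\eta_0}_{C^m}\le\ep$ and a global solution of \eqref{ns}--\eqref{data}, of finite energy per unit length, with the following properties. It is the local limit of periodic solutions whose data agree with $\eta_0$ on intervals exhausting $\R$. The average $\av\phi$ exists in $L^1_{loc}(dy\,dt)$ and is continuous in time with values in $L^1_{loc}(dy)$. For all sufficiently large $t$,
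\begin{equation}\label{law}
 \frac{Agt^2}{(\log t)^5}\le W(t)\le\frac{Agt^2}{5(1-A)} .
\end{equation}
In particular, $\log W(t)/\log t\to2$ as $t\to\infty$.
\end{thm}

Extending this solution trivially in a second horizontal variable gives the same statement in three dimensions.

\begin{remark}
These results fall short of the full empirical law in two ways. They lose logarithms, and they concern suitably chosen or Baire-generic data. Growth driven by the merger of short waves, for instance from compactly supported data, remains open. We also prove no upper bound for $h$, claim no uniqueness in the class \eqref{perlength}, and do not treat compressibility, surface tension or unequal viscosities.
\end{remark}

To prove Theorem \ref{long} we sum the entire amplitude expansion. In suitable units its $n$-th term contains wavenumbers $\abs k\le n$, which have growth rates at most $\sqrt n$. It is forced at a rate comparable to $n$, so the fast modes are never resonant and one time integration compensates for one horizontal derivative. Analytic methods of this kind were used for inviscid interfaces in \cite{SS,CO,DR}, and our spaces are modeled on those of Duchon and Robert \cite{DR}. Analyticity was used for the inviscid limit in \cite{SC}, and convergent instability expansions for boundary layers appear in \cite{GN}. Here uniformity in the viscosity comes from the coordinates of Section \ref{flat} and a maximum-norm resolvent estimate. No boundary layer expansion is needed.

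The paper is organized as follows. Section \ref{longsec} proves Theorem \ref{long}. Section \ref{arb} collects estimates that hold for solutions of any size. Section \ref{synth} combines long waves to prove Theorems \ref{finite} and \ref{mixing}.

\section{Nonlinear growth of long waves}\label{longsec}

In this section we measure lengths in units of $1/\kappa$ and times in units of $(Ag\kappa)^{-1/2}$. The equations keep their form, with $\kappa=1$, $Ag=1$, and $\mu$ replaced by
\[
 \nu=\mu\kappa^{3/2}/\sqrt{Ag}.
\]
Constants $C$ in this section depend only on $\rho_\pm$.

\subsection{A resolvent estimate}

Let $k\in\R$ and $\Re s>0$. Write $\nabla_k=(ik,\partial_z)$, ${}'=\partial_z$, and
\[
 \omega=\abs s+\nu k^2 .
\]
Let $Z=L^2(\R)\cap L^\infty(\R)$, normed by the sum of the two norms. For a vector $F$ and a matrix $G$ with entries in $Z$, consider the problem without gravity
\begin{equation}\label{res}
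 (s\rho_0+\nu k^2)w-\nu w''+\nabla_kq=F+\sqrt\nu\,(ikG_1+G_2'),\qquad ikw_1+w_2'=0 .
\end{equation}
Here $G_l$ is the column with entries $G_{1l},G_{2l}$.

\begin{lem}\label{resolvent}
Problem \eqref{res} has a unique solution $w=\mathcal R(F,G)\in H^1(\R)$, and $\mathcal R$ is holomorphic in $s$ as an operator on $L^2$. For $r=2$ and $r=\infty$,
\begin{equation}\label{resest}
 \omega\norm w_r+\sqrt{\nu\omega}\norm{\nabla_kw}_r\le C\left(\norm F_r+\sqrt\omega\norm G_r\right).
\end{equation}
\end{lem}

\begin{proof}
The weak form of \eqref{res} is
\begin{equation}\label{weak}
 \int s\rho_0w\cdot\bar v+\nu\nabla_kw:\overline{\nabla_kv}=\int F\cdot\bar v-\sqrt\nu\,G:\overline{\nabla_kv}
\end{equation}
for all $v\in H^1$ with $ikv_1+v_2'=0$. For $a_1,a_2\ge0$ we have $\abs{sa_1+a_2}\ge(\abs sa_1+a_2)/\sqrt2$. The Lax-Milgram theorem therefore gives existence, uniqueness, holomorphy and the case $r=2$. For $r=\infty$ put $N=\norm F_\infty+\sqrt\omega\norm G_\infty$. We work first at the scale $1/\abs k$ and then at the viscous scale.

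\emph{Step 1: the vertical velocity.} Let $k\ne0$, $z_0\in\R$, and $\varphi=\exp(-\delta\sqrt{1+k^2(z-z_0)^2})$ with $0<\delta\le1$. The field $v=\varphi w+ik^{-1}\varphi'w_2e_1$ is admissible in \eqref{weak}, and
\[
 \abs{v-\varphi w}\le\delta\varphi\abs w,\qquad\abs{\nabla_kv-\varphi\nabla_kw}\le C\delta\varphi\abs{\nabla_kw}.
\]
For a small $\delta$ depending only on $\rho_\pm$, we obtain
\[
 \int\varphi\left(\omega\abs w^2+\nu\abs{\nabla_kw}^2\right)\le C\int\varphi\left(\omega^{-1}\abs F^2+\abs G^2\right)\le\frac{CN^2}{\omega\abs k}.
\]
Thus $\omega\abs w+\sqrt{\nu\omega}\abs{\nabla_kw}$ has root mean square at most $CN$ on every interval of length $1/\abs k$. Since $w_2'=-ikw_1$, it follows that $\omega\norm{w_2}_\infty\le CN$.

\emph{Step 2: the pressure.} Set $Q=q-\nu w_2'-\sqrt\nu G_{22}$ and $S=\nu w_1'+\sqrt\nu G_{12}$. The two components of \eqref{res} read
\begin{align}
 Q'&=F_2+ik\sqrt\nu\,G_{21}-(s\rho_0+\nu k^2)w_2,\notag\\
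 (s\rho_0+2\nu k^2)w_1-S'&=F_1+ik\sqrt\nu\,(G_{11}-G_{22})-ikQ.\label{scalar}
\end{align}
The first gives $\abs{Q'}\le CN$, so $kQ$ oscillates by at most $CN$ on an interval of length $1/\abs k$. Integrate \eqref{scalar} against a bump function of unit mass adapted to this interval, moving the derivative off $S$. By Step 1 and $\sqrt\nu\abs k\le\sqrt\omega$, the resulting average of $kQ$ is at most $CN$. Hence the right side of \eqref{scalar} is bounded pointwise by $CN$. If $k=0$, then $w_2=0$ and the same conclusion is immediate.

\emph{Step 3: the horizontal velocity.} Let $d=\sqrt{\nu/\omega}$. Test \eqref{scalar} with $e^{-\delta\abs{z-z_0}/d}w_1$, again with $\delta$ small. As in Step 1, the functions $\omega w_1$, $\omega d\,w_1'$ and $S/d$ have root mean square at most $CN$ on every interval of length $d$. The first two bounds give $\omega\norm{w_1}_\infty\le CN$. Then \eqref{scalar} gives $\abs{S'}\le CN$, and so $\norm S_\infty\le CNd$. This implies $\sqrt{\nu\omega}\norm{w_1'}_\infty\le CN$. The other entries of $\nabla_kw$ are bounded by $\abs k\abs w$, which completes the proof.
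\end{proof}

\subsection{The linear growth rate}

For $k\ne0$, the interfacial force $\delta_0e_2$ differs by $\nabla_k(\frac12\sgn(z)e^{-\abs{kz}})$ from
\[
 f_k=\tfrac12(-ik\sgn z,\ \abs k)\,e^{-\abs{kz}} .
\]
Equivalently, $w_2(0)=\int w\cdot\bar f_k$ for divergence-free $w$. We put $f_0=0$. Since $\norm{f_k}_r\le C\abs k^{1-1/r}$ for $1\le r\le\infty$, H\"older's inequality gives
\begin{equation}\label{trace}
 \abs{w_2(0)}\norm{f_k}_r\le C\abs k\norm w_r .
\end{equation}
Write $\mathcal Rf_k=\mathcal R(f_k,0)$ and $\Gamma(k,s)=g\jr\,(\mathcal Rf_k)_2(0)$. Taking the Laplace transform of the linearized problem shows that $E(k,\cdot)$ has transform $1/(s-\Gamma(k,s))$.

\begin{lem}\label{growth}
There is a probability measure $\pi_0$ on $[0,\infty)$, depending only on $\rho_\pm$, with
\begin{equation}\label{Gamma}
 \Gamma(k,s)=\abs k\int\frac{d\pi_0(r)}{s+\nu k^2r}.
\end{equation}
For $k\ne0$ the equation $s=\Gamma(k,s)$ has exactly one positive root $\lambda(k)$, and \eqref{Ebound} holds. If $\nu$ is small in terms of $\rho_\pm$, then $\lambda(k)\ge\frac9{10}$ for $\frac9{10}\le\abs k\le1$.
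\end{lem}

\begin{proof}
Give the divergence-free $L^2$ fields the squared norm
\[
 \int\rho_0\abs w^2=\int\rho_0\left(\abs{w_2}^2+k^{-2}\abs{w_2'}^2\right).
\]
Subject to $w_2(0)=1$, it is minimized by $w_2=e^{-\abs{kz}}$. The functional $w\mapsto w_2(0)$ is therefore represented by a vector $v_k$ of squared norm $\abs k/(\rho_++\rho_-)$. Let $S_k\ge0$ be the self-adjoint operator of the form $\int\abs{\nabla_kw}^2$. As $g\jr=\rho_++\rho_-$ in our units,
\[
 \Gamma=(\rho_++\rho_-)\left((s+\nu S_k)^{-1}v_k,\ v_k\right).
\]
Dilation in $z$, with a change of sign of $w_1$ if $k<0$, identifies $S_k$ with $k^2S_1$ and $v_k$ with a multiple of $v_1$. The spectral theorem gives \eqref{Gamma}.

For $s>0$ the function $\Gamma$ is positive, decreasing and at most $\abs k/s$. So there is a unique positive root $\lambda$, and $\lambda\le\sqrt{\abs k}$. On the stated band $\Gamma(k,\frac9{10})\to\frac{10}9\abs k\ge1$ uniformly as $\nu\to0$, which gives the last assertion.

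The function $s-\Gamma$ maps the upper half plane to itself and is asymptotic to $s$ as $s\to i\infty$. By the Herglotz representation,
\[
 \frac1{s-\Gamma}=\int\frac{d\pi_1(r)}{s-r}
\]
for a probability measure $\pi_1$ on $\R$. The left side is real and analytic on $(0,\infty)\setminus\{\lambda\}$, so $\pi_1$ is carried by $(-\infty,0]\cup\{\lambda\}$. Its mass at $\lambda$ is $1/(1-\partial_s\Gamma(k,\lambda))$. This is at least $\frac12$, because \eqref{Gamma} gives $-\partial_s\Gamma(k,\lambda)\le\Gamma(k,\lambda)/\lambda=1$. Since $E=\int e^{rt}d\pi_1(r)$, we obtain \eqref{Ebound}.
\end{proof}

\subsection{An algebra of amplitude expansions}

Fix $T>0$, a nonzero $\eta_0$ as in Theorem \ref{long}, and $\gamma=\frac45$. For functions of $k$ set
\[
 \abs f_*=\norm f_{L^1(dk)}+\vartheta\norm f_{L^2(dk)},
\]
where $\vartheta>0$ is so small that $\abs{e^{\lambda T}\hat\eta_0}_*\le2\fa(T)$. This norm is submultiplicative under convolution for every $\vartheta$. Its second part serves only to give our solution finite energy.

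A function \emph{of degree} $n\ge1$ is one represented as
\[
 f^n(x,z,t)=\int_{\abs k\le n}\int_\R e^{ikx+s(t-T)}\hat f^n(k,\tau,z)\,d\tau\,dk,\qquad s=n\gamma+i\tau .
\]
For $j=0,1,2$, let $Y^j$ be the Banach space of sequences $f=(f^n)_{n\ge1}$ of such functions with
\[
 \norm f_{Y^j}=\sum_{n\ge1}\abs{\Big(\int\omega^j\,\Vert\hat f^n(k,\tau,\cdot)\Vert_Z^2\,d\tau\Big)^{1/2}}_*<\infty .
\]
Derivatives act term by term, and products are defined by $(f\tilde f)^n=\sum_{i+l=n}f^i\tilde f^l$. Let $X$ be the space with norm
\[
 \norm f_X=\norm f_{Y^2}+\norm{\sqrt\nu\,\nabla f}_{Y^1}.
\]

\begin{lem}\label{algebra}
Multiplication is bounded from $Y^1\times Y^1$ to $Y^0$, from $Y^2\times Y^j$ to $Y^j$, and from $X\times X$ to $X$. The derivatives $\dt$ and $\partial_x$ are bounded from $Y^2$ to $Y^0$. The multipliers $\dt^{-1}=1/s$ and $\partial_x\dt^{-1}=ik/s$ are bounded on $X$. All the bounds are absolute constants.
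\end{lem}

\begin{proof}
The transform of a product is a convolution in $(k,\tau)$, under which the values of $k$ and of $s$ add. The space $Z$ is a Banach algebra. Since $\omega\ge\abs{\gamma+i\tau}$, both $\norm{\omega^{-1}}_{L^2_\tau}$ and $\norm{\omega^{-1/2}}_{L^4_\tau}$ are uniformly bounded. So the weighted $L^2_\tau$ norms in $Y^2$ and $Y^1$ control the $L^1_\tau$ and $L^{4/3}_\tau$ norms, respectively. Young's inequalities $L^1*L^2\subset L^2$ and $L^{4/3}*L^{4/3}\subset L^2$ give the two products with values in $Y^0$. The other products follow from these, the inequality
\[
 \omega(k+\tilde k,s+\tilde s)\le2\omega(k,s)+2\omega(\tilde k,\tilde s),
\]
and the Leibniz rule. The remaining claims follow from $\max(1,\abs k)\le n\le\abs s/\gamma$.
\end{proof}

For $t\le T$ we have $\abs{e^{s(t-T)}}\le1$. If $f\in Y^0$, the series $\sum_nf^n$ therefore converges in $L^2(\Omega\times(-\infty,T))$, by Plancherel's theorem. If $f\in Y^2$, it also converges in $L^\infty$, and its sum is bounded by $C\norm f_{Y^2}$. Summation respects the products and derivatives of Lemma \ref{algebra}.

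Call $f$ \emph{causal} if every $f^n$ vanishes for $t<0$. A product with a causal factor is causal. By the Paley-Wiener theorem, causality in degree $n$ is preserved by any multiplier that is holomorphic in $s$ and bounded on $L^2_z$ for $\Re s\ge n\gamma$. On causal elements $\dt^{-1}=\int_0^t$.

We can now restore gravity in all degrees but the first.

\begin{lem}\label{solve}
Let $F\in Y^0$ and $G\in Y^1$ be causal, with no terms of degree one. There is a causal, divergence-free $w=\mathcal S(F,G)\in X$, linear in $(F,G)$ and with no term of degree one, such that in each degree
\[
 \rho_0\dt w-\nu\Delta w+\nabla q=g\jr\,(\dt^{-1}w_2)\,\delta_0e_2+F+\sqrt\nu\,\partial_lG_l .
\]
Moreover, $\norm w_X\le C(\norm F_{Y^0}+\norm G_{Y^1})$.
\end{lem}

\begin{proof}
Let $n\ge2$, $\abs k\le n$ and $\Re s\ge n\gamma$. By \eqref{Gamma},
\[
 \abs{\frac\Gamma s}\le\frac{\abs k}{\abs s^2}\le\frac1{n\gamma^2}\le\frac{25}{32}.
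\]
With $v=\mathcal R(\hat F^n,\hat G^n)$, the transformed equation is solved by
\[
 \hat w^n=v+\frac{g\jr\,v_2(0)}{s-\Gamma}\,\mathcal Rf_k .
\]
By \eqref{trace} and $\abs k\le C\abs{s-\Gamma}$, the second term is $\mathcal R$ applied to a force of $L^r$ norm at most $C\norm v_r$. Since $\omega\ge\gamma$, it follows that $\hat w^n$ satisfies \eqref{resest} for $r=2,\infty$. This gives the bound in $X$. The formula is holomorphic in $s$, so $w$ is causal.
\end{proof}

\subsection{Proof of Theorem \ref{long}}\label{longproof}

Take $\nu\le1$ small enough for Lemma \ref{growth}, and let $\fa(T)\le c_0$. It suffices to prove the conclusion at time $T$.

We begin with the terms of degree one. Let $w^1$ be the causal function of degree one obtained by applying the multiplier $\mathcal R$ to the force
\[
 g\jr\,\mathbf 1_{[0,T]}(t)\int e^{ikx}E(k,t)\hat\eta_0(k)f_k(z)\,dk .
\]
By causality, the cutoff at $T$ has no effect at earlier times. Thus on $[0,T]$ the field $w^1$ is the linearized velocity, and $\eta_\lin=\eta_0+\dt^{-1}w^1_2\vert_{z=0}$. Because $\lambda(k)-\gamma\ge\frac1{10}$,
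\[
 \int_0^Te^{-2\gamma(t-T)}E(k,t)^2\,dt\le5e^{2\lambda(k)T}.
\]
Plancherel's theorem and Lemma \ref{resolvent} now give $\norm{w^1}_X\le C\fa(T)$.

Next let $\zeta_0=\eta_0(x)e^{-z^2}$ and $b_0=e^{\gamma(t-\abs t)}\nabla\zeta_0$. We regard $b_0$ as a function of degree one. It equals $\nabla\zeta_0$ for $t\ge0$. The Fourier transform of $e^{-\gamma\abs t}$ decays like $\tau^{-2}$, so
\[
 \norm{b_0}_X\le Ce^{\gamma T}\abs{\hat\eta_0}_*\le C\fa(T).
\]

We seek $w=w^1+w^\sharp$, where $w^\sharp\in X$ is real, causal, divergence-free and has no term of degree one. For $t\ge0$, the gradient of $\zeta=\zeta_0+\dt^{-1}w_2$ is
\begin{equation}\label{bform}
 b=b_0+\partial_x\dt^{-1}(w_2,-w_1),
\end{equation}
since $\partial_zw_2=-\partial_xw_1$. We take \eqref{bform} as the definition of $b\in X$. By Lemma \ref{algebra}, $b-b_0$ is a bounded linear function of $w\in X$, so no derivative is lost.

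When $\norm b_X$ is small, $1/J-1$ is a convergent power series in the algebra $X$. By Lemma \ref{algebra}, each product in the first line of \eqref{types} is a bounded multilinear map from copies of $X$ to $Y^0$, and each product in the second line is one to $Y^1$. Every product has at least two factors, one of which is causal. Hence $F$ and $G$ are causal and have no terms of degree one. On the ball $\norm{w^\sharp}_X\le\fa(T)$, the map
\[
 w^\sharp\mapsto\mathcal S(F,G)
\]
is therefore bounded by $C\fa(T)^2$ and has Lipschitz constant at most $C\fa(T)$. For small $c_0$ it has a fixed point, and $\norm{w^\sharp}_X\le C\fa(T)^2$.

Summing the series gives a solution of \eqref{flatsys} on $[0,T]$ with $w(0)=0$ and $\abs b\le\frac12$. The functions $w$ and $b$ are bounded, and they lie in $L^2(\Omega\times(0,T))$ together with their first derivatives in space and time. So $\Phi$ is bi-Lipschitz. The field $u=(Mw)\circ\Phi^{-1}$ is bounded, with $u,\nabla u,\dt u\in L^2L^2$. If $v$ is smooth, compactly supported and divergence-free, then $M^{-1}(v\circ\Phi)$ is a divergence-free $H^1$ field for almost every $t$. We may thus reverse the computation of Section \ref{flat}, and $(\rho_0(y-\eta),u)$ is a solution of \eqref{ns}--\eqref{data}. By Lemma \ref{stability} below, it is the only one.

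Finally, $\eta-\eta_\lin=\dt^{-1}w^\sharp_2\vert_{z=0}$. By Lemma \ref{algebra}, this function and its $x$ derivative are bounded by $C\fa(T)^2$. Undoing the scaling proves the theorem. \qed

\section{Estimates for arbitrary solutions}\label{arb}

We return to the original units. Constants may now depend on $\rho_\pm$, $g$, $\mu$ and the time $T$. We cover $\Omega$ by unit squares $Q$ with bounded overlap and write $\norm f_{H^j_\ul}=\sup_Q\norm f_{H^j(Q)}$. On the time interval $(0,T)$ define
\[
 [U]_T=\norm U_{L^1W^{1,\infty}}+\norm U_{L^2H^2_\ul}+\Vert\sqrt t\,U\Vert_{L^\infty H^2_\ul}+\Vert\sqrt t\,\dt U\Vert_{L^2H^1_\ul}.
\]
Since $\norm{U\cdot\nabla U}_{H^1_\ul}\le C\norm U_{H^2_\ul}^2$, this quantity also controls $\sqrt t\,\dot U$ in $L^2H^1_\ul$.

\subsection{Global existence}

Without gravity, the next result is due to Paicu, Zhang and Zhang \cite{PZZ}. We follow their estimates, using local elliptic bounds because $\theta$ need not be square integrable.

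\begin{prop}\label{exist}
For $\eta_0\in H^2$ there is a global solution of \eqref{ns}--\eqref{data}. The quantities $\norm u_{L^\infty H^1}$, $\norm{\dt u}_{L^2L^2}$ and $[u]_T$ are bounded in terms of $\norm{\eta_0}_2$, $T$, $\Omega$ and the physical parameters.
\end{prop}

\begin{proof}
As in \cite{PZZ}, existence follows by smoothing the data, here both $\rho_0$ and $\eta_0$, and passing to the limit. What is needed are a priori bounds for smooth solutions that involve no derivative of the density.

The energy identity
\begin{equation}\label{energy}
 \frac12\frac d{dt}\int\rho\abs u^2+\mu\norm{\nabla u}_2^2=-g\int\theta u_2
\end{equation}
and \eqref{theta} bound $u$ in $L^\infty L^2\cap L^2H^1$ and $\theta$ in $L^\infty H^{-1}$. The interior estimate for the steady Stokes system with force $-\rho(\dot u+ge_2)$ gives
\begin{equation}\label{stokes}
 \norm u_{W^{2,r}(Q)}\le C\left(1+\norm{\dot u}_{L^r(2Q)}+\norm u_{H^1(2Q)}\right),\qquad r=2,4 .
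\end{equation}
Put $\beta=1+\norm u_{H^2_\ul}$. Summing Ladyzhenskaya's inequality over the squares gives $\norm{\nabla u}_4^2\le C\beta\norm{\nabla u}_2$. Therefore
\begin{equation}\label{beta}
 \beta\le C(1+\norm{\dot u}_2+\norm u_{H^1}),\qquad\norm{u\cdot\nabla u}_2^2\le C\beta\norm u_{H^1}^2 .
\end{equation}
Testing the momentum equation with $a=\dt u$ yields
\[
 \frac d{dt}\left(\frac\mu2\norm{\nabla u}_2^2+g\int\theta u_2\right)+\int\rho\abs{\dot u}^2=\int\rho(\dot u+ge_2)\cdot(u\cdot\nabla u).
\]
By \eqref{beta}, the right side is at most $\frac12\int\rho\abs{\dot u}^2+C(1+\norm u_{H^1}^4)$. Gronwall's inequality bounds $u$ in $L^\infty H^1$, both $\dot u$ and $a$ in $L^2L^2$, and $\beta$ in $L^2(0,T)$. Then \eqref{beta} also gives $\beta\le C(1+\norm a_2)$.

Next differentiate the momentum equation in time and test with $a$:
\[
 \frac12\frac d{dt}\int\rho\abs a^2+\mu\norm{\nabla a}_2^2=-\int\rho u\cdot\nabla\big((a+u\cdot\nabla u+ge_2)\cdot a\big)-\int\rho(a\cdot\nabla u)\cdot a .
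\]
The terms quadratic in $a$ are at most $C\beta\norm a_2\norm a_{H^1}$, and the gravity term is at most $C\norm a_{H^1}$. The terms cubic in $u$ are at most
\[
 C\sum_Q\norm u_{H^1(Q)}\norm u_{H^2(Q)}^2\norm a_{H^1(Q)}\le C\beta^2\norm a_{H^1}.
\]
So the right side is bounded by $C\beta(1+\norm a_2)\norm a_{H^1}$. Multiplying by $t$ and using Gronwall's inequality bounds $\sqrt t\,a$ in $L^\infty L^2\cap L^2H^1$, and hence $\sqrt t\,\beta$ in $L^\infty$. Finally, \eqref{stokes} with $r=4$ gives
\[
 \norm u_{W^{1,\infty}}\le C\big(\beta^2+\norm a_2^{1/2}\norm a_{H^1}^{1/2}\big),
\]
which is integrable in time.
\end{proof}

In particular, $\rho$ is transported by a bi-Lipschitz flow of bounded displacement, and $\theta$ vanishes for large $\abs y$ on bounded time intervals.

\subsection{Stability}

We need a stability estimate whose constant does not depend on the period. The idea of measuring the difference of densities in $W^{-1,4}$ is taken from \cite{CSV}.

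\begin{lem}\label{stability}
Let $(\rho,u)$ be a solution on $[0,T]$. Let $U$ be divergence-free, with $U(0)=0$, $U\in L^\infty H^1$, $\dt U\in L^2L^2$ and $[U]_T\le M_0$. Let $\varrho$ be the density transported by $U$ from $\rho(0)$. Suppose that
\[
 \abs{\int\mathcal N(\varrho,U)\cdot v}\le f(t)\norm v_{H^1}\quad\text{for all divergence-free }v\in H^1,
\]
and put $\delta=\norm f_{L^2(0,T)}$. Then
\begin{equation}\label{stab1}
 \norm{u-U}_{L^2H^1}\le C\delta .
\end{equation}
In particular, solutions are unique. In the periodic case, also
\begin{equation}\label{stab2}
 \sup_{t\le T}\norm{\rho-\varrho}_1\le C(L\delta)^{2/3}.
\end{equation}
The constants depend on $M_0$ and $\norm{\eta_0'}_\infty$, but not on $L\ge1$.
\end{lem}

\begin{proof}
Let $v=u-U$, and let $\Psi_{t,t'}$ be the flow of $U$ from time $t'$ to time $t$. From $(\dt+U\cdot\nabla)(\rho-\varrho)=-\diverge(\rho v)$ we get
\begin{equation}\label{duhamel}
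 \int(\rho-\varrho)(t)\,\varphi=\int_0^t\!\!\int\rho v\cdot\nabla(\varphi\circ\Psi_{t,t'})\,dt'.
\end{equation}
Set $\norm\varphi_\sharp^2=\sum_Q\norm\varphi_{W^{1,4/3}(Q)}^2$. The maps $\Psi_{t,t'}$ preserve area and have bounded Lipschitz constants and displacements. Composition with them is therefore bounded in $\norm\cdot_\sharp$. Since $H^1(Q)\subset L^4(Q)$, the right side of \eqref{duhamel} is at most $C\norm\varphi_\sharp\int_0^t\norm v_{H^1}$. By approximation we may take $\varphi=(\dot U+ge_2)\cdot v$, for which
\[
 \norm\varphi_\sharp\le C(1+\Vert\dot U\Vert_{H^1_\ul})\norm v_{H^1}.
\]
Subtracting the momentum equations and testing with $v$ gives
\[
 \frac12\frac d{dt}\int\rho\abs v^2+\mu\norm{\nabla v}_2^2=-\int\rho(v\cdot\nabla U)\cdot v-\int(\rho-\varrho)\varphi-\int\mathcal N(\varrho,U)\cdot v .
\]
Thus $\mathcal E=\int\rho\abs v^2+\mu\int_0^t\norm v_{H^1}^2$ satisfies
\[
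 \mathcal E'\le C\left(1+\norm{\nabla U}_\infty+t\Vert\dot U\Vert_{H^1_\ul}^2\right)\mathcal E+Cf^2,
\]
and \eqref{stab1} follows. If $U$ is the velocity from Proposition \ref{exist}, then $f=0$. So $u=U$, and $\rho=\varrho$ by \eqref{duhamel}. This proves uniqueness.

By uniqueness, $u$ has an area-preserving Lipschitz flow $\Xi_t$. For $a\in\Omega$, Gronwall's inequality gives
\[
 d(a):=\sup_{t\le T}\abs{\Psi_{0,t}(\Xi_t(a))-a}\le C\int_0^T\abs{v(\Xi_t(a),t)}\,dt,
\]
so $\norm d_2\le C\delta$. If $\rho$ and $\varrho$ differ at $(\Xi_t(a),t)$, then $a$ lies within distance $d(a)$ of the initial interface. For every $\ep>0$, the set of such $a$ has area at most $C(\ep L+\delta^2/\ep^2)$. Optimizing in $\ep$ gives \eqref{stab2}.
\end{proof}

\begin{lem}\label{lsc}
In the non-periodic case, let $\eta_0^n\rightharpoonup\eta_0$ weakly in $H^2(\R)$ and $t_n\to t$. The corresponding penetration depths satisfy $h(t)\le\liminf h^n(t_n)$.
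\end{lem}

\begin{proof}
The data converge locally uniformly, and the bounds of Proposition \ref{exist} are uniform in $n$. Along a subsequence, $u^n$ converges in $C([0,T];L^2_{loc})$, and $\rho^n$ converges weak-$*$, uniformly in time. The limit satisfies the same bounds and solves \eqref{ns} in conservation form. Its density is transported by a Lipschitz flow, so it takes the values $\rho_\pm$. It is thus the unique solution with datum $\eta_0$, and $\rho^n(t_n)\to\rho(t)$ weak-$*$ along the whole sequence. If $\rho(t)=\rho_-$ on a set of positive area above some level, the same must hold for $\rho^n(t_n)$ when $n$ is large. The heavy fluid is treated in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}\label{upperproof}

We may assume that $\eta_0\ne0$. Let $\sigma=\abs{\av\phi-\mathbf 1_{y>0}}$ and define $H(t)\ge0$ by $\frac32H^2=\int\abs y\sigma\,dy$. Then $H(0)\le\norm{\eta_0}_\infty$. Integrating the inequality
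\[
 \sigma(1-\sigma)\le\frac{\abs y\sigma}{d}+\frac14\Big(1-\frac{\abs y}d\Big)_+^2
\]
and minimizing over $d>0$ gives $W\le H$. Since $\av{u_2}=0$, the transport equation yields
\begin{equation}\label{Hprime}
 \left(\tfrac32H^2\right)'=-\int\av{(\phi-\av\phi)u_2}dy\le H^{1/2}\Big(\int\av{u_2^2}dy\Big)^{1/2}.
\end{equation}
The energy identity \eqref{energy} becomes
\begin{equation}\label{balance}
 \frac12\int\av{\rho\abs u^2}dy+\mu\int_0^t\!\!\int\av{\abs{\nabla u}^2}dy=\frac32g\jr\left(H^2-H(0)^2\right).
\end{equation}
In particular, $H\ge H(0)>0$. Using the kinetic energy in \eqref{Hprime} gives
\[
 (\sqrt H)'\le\sqrt{\frac{g\jr}{12\rho_-}}=\sqrt{\frac{Ag}{6(1-A)}},
\]
which is the first bound. Using instead Poincar\'e's inequality $\av{u_2^2}\le L^2\langle\abs{\nabla u}^2\rangle$ and integrating in time gives
\[
 2\left(H^{3/2}-H(0)^{3/2}\right)\le LH\sqrt{\frac{3g\jr t}{2\mu}} .
\]
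Dividing by $2H$ gives the second. \qed

\section{Solutions with nearly quadratic growth}\label{synth}

\subsection{A sequence of long waves}

Let $T_j=e^{\sqrt j}$ and $I_j=[T_{j-1},T_j]$. For large $j$ choose $\kappa_j$ so that $2\pi/\kappa_j$ is an integer and
\[
 \tfrac92\log T_j\le T_j\sqrt{Ag\kappa_j}\le5\log T_j .
\]
Then $\kappa_j\to0$, so Theorem \ref{long} applies. Fix a function $\psi_0$ whose Fourier transform is smooth, even, nonnegative, of integral one, and supported in $\frac9{10}\le\abs k\le1$. Define a wave packet and a periodic wave by
\[
 \eta_j^{\rm loc}(x)=\frac{a_j}{\kappa_j}\psi_0(\kappa_jx),\qquad\eta_j^{\rm per}(x)=\frac{\tilde a_j}{\kappa_j}\cos(\kappa_jx).
\]
In each case we choose the positive coefficient so that $\fa(T_j)=c_1:=\min\{c_0,1/(8C_0)\}$.

\begin{lem}\label{blocks}
There is $\alpha>0$, depending only on $\rho_\pm$, such that the following holds for large $j$. For $t\in I_j$, the penetration depth of the solution with datum $\eta_j^{\rm loc}$ and the mixing width of the solution with datum $\eta_j^{\rm per}$ both exceed $\alpha Agt^2/(\log t)^2$. Moreover, for every $m$,
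\begin{equation}\label{small}
 \Vert\eta_j^{\rm loc}\Vert_{H^m}+\Vert\eta_j^{\rm per}\Vert_{C^m}\le C_me^{-\sqrt j}.
\end{equation}
\end{lem}

\begin{proof}
On the Fourier support we have $\lambda(k)T_j\ge4\log T_j$. So $a_j,\tilde a_j\le c_1T_j^{-4}$. Since $1/\kappa_j\le AgT_j^2$, this gives \eqref{small}.

Next, $\sqrt{Ag\kappa_j}\,(T_j-T_{j-1})\le5\sqrt j(\sqrt j-\sqrt{j-1})\le5$. Hence $e^{-5}c_1\le\fa(t)\le c_1$ on $I_j$. With $D=\fa(t)/\kappa_j$, Theorem \ref{long} gives
\[
 \norm{\eta-\eta_\lin}_\infty\le\frac D8,\qquad D\ge\frac{c_1}{25e^5}\,\frac{Agt^2}{(\log t)^2}.
\]
For the packet, \eqref{Ebound} gives $\eta_\lin(0,t)\ge D/2$ and $\eta_\lin(\pi/\kappa_j,t)\le-D/4$. Thus $h(t)\ge D/8$. For the periodic wave, $\eta_\lin$ is a cosine of amplitude at least $D/2$. So $\eta\ge D/8$ on a third of each period and $\eta\le-D/8$ on another third. Then $\frac13\le\av\phi\le\frac23$ for $\abs y<D/8$, and $W(t)\ge D/18$.
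\end{proof}

\subsection{Proof of Theorem \ref{finite}}\label{finiteproof}

Let $\mathcal O_j$ be the set of $\eta_0\in H^m(\R)$ for which \eqref{hbound} holds throughout $I_j$. It is invariant under translations and contains $\eta_j^{\rm loc}$ for large $j$. By Lemma \ref{lsc} and the compactness of $I_j$, its complement is weakly sequentially closed.

Write $K$ as an increasing union of compact sets $K_j$. Let $\mathcal B$ be the closed ball of radius $\ep$ in $H^m$ with its weak topology, which is metrizable. Since $K_j$ is compact, the set
\[
 \mathcal V_j=\{\xi\in\mathcal B:\xi+K_j\subset\mathcal O_j\}
\]
is open in $\mathcal B$. By \eqref{small}, we may fix a large $j_0$ with $\sum_{j>j_0}\Vert\eta_j^{\rm loc}\Vert_{H^m}\le\ep$. Starting from $\xi_{j_0}=0$ and $V_{j_0}=\mathcal B$, we construct
\[
 \xi_j=\xi_{j-1}+\eta_j^{\rm loc}(\cdot-R_j)
\]
and open sets $V_j\ni\xi_j$ in $\mathcal B$ with $\overline{V_j}\subset V_{j-1}\cap\mathcal V_j$.

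For the inductive step it suffices to show that $\xi_j\in V_{j-1}\cap\mathcal V_j$ when $R_j$ is large. As $R_j\to\infty$ we have $\xi_j\rightharpoonup\xi_{j-1}$, which gives the first membership. For the second, let $R^n\to\infty$ and $\eta^n\in K_j$. By compactness,
\[
 \eta_j^{\rm loc}+(\xi_{j-1}+\eta^n)(\cdot+R^n)\rightharpoonup\eta_j^{\rm loc}.
\]
So the left side lies in $\mathcal O_j$ for large $n$, and translating back gives the claim.

By \eqref{small}, the $\xi_j$ converge in every Sobolev space to some $\xi$. It lies in every $\overline{V_j}$, so $\xi+K_j\subset\mathcal O_j$ for all $j>j_0$. This proves the first assertion. Density follows by taking $K$ to be a single point.

Each $\mathcal O_j$ is open in norm, so $\bigcap_n\bigcup_{j\ge n}\mathcal O_j$ is a $G_\delta$ set. It is dense by the first assertion, and this proves the second. \qed

\subsection{Gluing periodic solutions}

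Widely separated packets contribute nothing to horizontal averages. For Theorem \ref{mixing}, each wave must occupy a definite fraction of the line. We show that long stretches of two periodic solutions can be joined with an error that is negligible on average.

Let $\eta^1,\eta^2$ be smooth, even and $\ell$-periodic, with solutions $(\rho^i,u^i)$. Fix $T>0$, $0<p<\frac12$, and a smooth nondecreasing function $\chi$ that vanishes on $(-\infty,0]$ and equals one near $+\infty$. For a large multiple $L$ of $\ell$, define smooth, even, $L$-periodic functions by
\[
 \chi_2(x)=\chi\big(\abs x-(1-p)L/2\big)\quad\text{for }\abs x\le L/2,\qquad\chi_1=1-\chi_2 .
\]
Let $(\rho,u)$ be the $L$-periodic solution with datum $\sum_i\chi_i\eta^i$. We measure the gluing error by
\[
 e(x)=\int_0^T\!\!\int_\R\Big(\big\vert\phi-{\textstyle\sum}\chi_i\phi^i\big\vert+\big\vert u-{\textstyle\sum}\chi_iu^i\big\vert^2+\big\vert\nabla u-{\textstyle\sum}\chi_i\nabla u^i\big\vert^2\Big)\,dy\,dt .
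\]

\begin{lem}\label{glue}
As $L\to\infty$, we have $\av e\to0$ and
\begin{equation}\label{convex}
 \sup_{t\le T}\norm{\av\phi-(1-p)\av{\phi^1}-p\av{\phi^2}}_{L^1(dy)}\to0 .
\end{equation}
\end{lem}

\begin{proof}
Constants in this proof are independent of $L$. By uniqueness and symmetry, $u^i_1$ is odd in $x$ and so has zero horizontal mean. Hence $u^i=(\partial_y\psi^i,-\partial_x\psi^i)$, where $\psi^i$ is the mean-zero antiderivative of $-u_2^i$ in $x$. The function $\psi^i$ obeys the same bounds as $u^i$. Set
\[
 U=(\partial_y,-\partial_x)\sum_i\chi_i\psi^i ,
\]
so that $[U]_T\le C$, and let $\varrho$ be transported by $U$ from $\rho(0)$. Particles move a bounded distance. Therefore, outside two vertical strips of bounded width in each period, $(\varrho,U)$ coincides with the pair $(\rho^i,u^i)$ for which $\chi_i=1$.

We now estimate $\mathcal N(\varrho,U)$. On one period, $\theta^i$ is bounded and has bounded support, so $\rho^i\dot u^i+g\theta^ie_2\in L^2L^2$. Its divergence-free part is $\mu\Delta u^i$, which shows that $u^i\in L^2H^2$. Its gradient part is
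\[
 \mathcal N(\rho^i,u^i)=\nabla q^i+c^i(y,t)e_2,\qquad\av{q^i}=0,
\]
and $q^i\in L^2L^2$ by Poincar\'e's inequality. Since $\av{u^i_2}=0$,
\[
 c^i=\av{\theta^i\dt u_2^i+\rho^iu^i\cdot\nabla u_2^i+g\theta^i}\in L^2(0,T;L^1(dy)).
\]
For an $L$-periodic, divergence-free $v\in H^1$ we may write
\begin{multline*}
 \int\mathcal N(\varrho,U)\cdot v=\int\Big(\mathcal N(\varrho,U)-\sum_i\chi_i\,\mathcal N(\rho^i,u^i)-\sum_i\chi_i'q^ie_1\Big)\cdot v\\
 +\sum_i\int\chi_i(x)c^i(y,t)v_2 .
\end{multline*}
The expression in parentheses is supported in the two strips and is bounded in $L^2L^2$.

The last sum is not localized, because the two solutions carry different mean pressure drops across their mixing layers. To bound it, note that $v_2$ has zero horizontal mean and that for $k\ne0$
\[
 \sup_y\abs{\hat v_2(k,y)}^2\le\norm{\hat v_2}_{L^2_y}\norm{\partial_y\hat v_2}_{L^2_y}\le\abs k\norm{\hat v(k,\cdot)}_{L^2_y}^2 .
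\]
Thus $\norm{v_2(\cdot,y)}_{\dot H^{-1/2}}\le\norm v_2$ for every $y$. Also $\norm{\chi_i}_{\dot H^{1/2}}^2\le\norm{\chi_i}_2\norm{\chi_i'}_2\le C\sqrt L$. So the sum is at most $CL^{1/4}\norm v_2\sum_i\norm{c^i}_{L^1(dy)}$.

Lemma \ref{stability} therefore applies with $\delta\le CL^{1/4}$ and gives
\[
 \norm{u-U}_{L^2H^1}^2\le CL^{1/2},\qquad\sup_{t\le T}\norm{\rho-\varrho}_1\le CL^{5/6}.
\]
Replacing $(\varrho,U,\nabla U)$ by $\sum\chi_i(\rho^i,u^i,\nabla u^i)$ adds a bounded error, located in the strips. Dividing by $L$ shows that $\av e\to0$. It also gives \eqref{convex}, since $\av{\chi_2(\phi^2-\phi^1)}\to p\av{\phi^2-\phi^1}$ uniformly and these functions have bounded support in $y$.
\end{proof}

\subsection{Proof of Theorem \ref{mixing}}\label{mixingproof}

\emph{Step 1: periodic approximations.} Let $p_j=j^{-5/4}$, and take $j_0$ so large that Lemma \ref{blocks} applies for $j>j_0$ and $\sum_{j>j_0}p_j<\frac12$. Start with $\xi_{j_0}=0$, $L_{j_0}=1$ and $x_{j_0}=0$.

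Suppose that $\xi_{j-1}$ is smooth and even, with integer period $L_{j-1}$. Apply Lemma \ref{glue} with
\[
 \eta^1=\xi_{j-1},\quad\eta^2=\eta_j^{\rm per},\quad T=T_j,\quad p=p_j,
\]
with $\ell$ a common integer period that is a multiple of $L_{j-1}$, and with $\chi$ a fixed profile dilated by $2^j$. Call the glued datum $\xi_j$, its period $L_j$, its solution $(\rho_j,u_j)$, and the error $e_j$. We take $L_j\ge j$ so large that the quantity in \eqref{convex} is at most $4^{-j}$.

By enlarging $L_j$, we can also find $x_j\in x_{j-1}+L_{j-1}\mathbb Z$ with $\abs{x_j}\le L_j/8$ and
\begin{equation}\label{maximal}
 \sup_{R\ge1}\av{e_j(x_j+\cdot)}_R\le4^{-j}.
\end{equation}
Indeed, by the weak-type maximal inequality there is a point of $[-L_j/16,L_j/16]$ at which the Hardy-Littlewood maximal function of $e_j$ is at most an absolute multiple of $\av{e_j}$. If $x_j$ is within $L_{j-1}$ of this point, the left side of \eqref{maximal} is at most $C(1+L_{j-1})\av{e_j}$. This tends to zero as $L_j\to\infty$.

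For every $n$, the Leibniz rule gives
\[
 \norm{\xi_j}_{C^n}\le(1+C_n2^{-j})\left(\norm{\xi_{j-1}}_{C^n}+\Vert\eta_j^{\rm per}\Vert_{C^n}\right).
\]
By \eqref{small}, these norms are bounded in $j$. For $n=m$ they are at most $\ep$ if $j_0$ is large.

\emph{Step 2: the limit.} Translate every object of stage $j$ so that $x_j$ becomes the origin. The two translations applied to $(\rho_{j-1},u_{j-1})$ agree, because it is $L_{j-1}$-periodic. The cutoff $\chi_2$ of stage $j$ now vanishes for $\abs x\le L_j/8$. So $\xi_j=\xi_{j-1}$ there, and the data stabilize on compact sets to some $\eta_0\in C_b^\infty$ with $\norm{\eta_0}_{C^m}\le\ep$. By \eqref{maximal}, $\rho_j$ converges in $L^1_{loc}$, and $u_j,\nabla u_j$ converge in $L^2_{loc}$, on $\R^2\times[0,\infty)$. The limit $(\rho,u)$ is a distributional solution with datum $\eta_0$, and $\rho\in\{\rho_-,\rho_+\}$.

For a nonnegative $L_j$-periodic function $f$, the vanishing of $\chi_2$ near the origin gives
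\begin{equation}\label{five}
 \av{\chi_2f}_R\le5\av{\chi_2f}\quad\text{for all }R.
\end{equation}
If $f$ is $\ell$-periodic and $L_j$ is large, as we may assume, the right side is at most $10p_j\av f$.

Fix $T$, and let $\mathcal E_j^2$ be the supremum in \eqref{perlength} for $u_j$. By \eqref{balance} and the first bound for $H$ in Section \ref{upperproof}, the waves $\eta_j^{\rm per}$ have uniformly bounded mean energy and dissipation on $[0,T]$. For $T_j\ge T$, convexity, \eqref{maximal} and \eqref{five} give
\[
 \mathcal E_j\le\left(\mathcal E_{j-1}^2+Cp_j\right)^{1/2}+2^{-j}.
\]
Since $\sum p_j<\infty$, the $\mathcal E_j$ are bounded. Hence $u$ satisfies \eqref{perlength}.

In the same way, for $Y>0$ and $T_j\ge T$,
\[
 \sup_{R\ge1}\int_0^T\!\!\int_{-Y}^Y\av{\abs{\phi_j-\phi_{j-1}}}_R\,dy\,dt\le4^{-j}+20\,YTp_j .
\]
The right side is summable, so the limits in $j$ and $R$ commute. Thus $\av\phi$ exists and equals $\lim_j\av{\phi_j}$. By \eqref{convex}, the latter limit exists in $C([0,T];L^1_{loc}(dy))$.

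\emph{Step 3: the mixing width.} The upper bound in \eqref{law} follows from Proposition \ref{upper}, applied to each $\phi_j$, and Fatou's lemma.

For the lower bound let $t\in I_j$, and let $\phi_j^{\rm per}$ belong to the solution with datum $\eta_j^{\rm per}$. Iterating \eqref{convex} over the stages $j,j+1,\dots$ gives, at time $t$,
\[
 \av\phi=P_j\langle\phi_j^{\rm per}\rangle+(1-P_j)\tilde\phi+r,\qquad P_j=p_j\prod_{i>j}(1-p_i)\ge\frac{p_j}2,
\]
where $0\le\tilde\phi\le1$ and $\norm r_{L^1(dy)}\le1$. The function $\sigma(1-\sigma)$ is concave, nonnegative and $1$-Lipschitz on $[0,1]$. By Lemma \ref{blocks},
\[
 W(t)\ge\frac{p_j}2\,\frac{\alpha Agt^2}{(\log t)^2}-1 .
\]
Since $t\ge T_{j-1}$, we have $j\le1+(\log t)^2$. So $W(t)\ge cAgt^2/(\log t)^{9/2}-1$ with $c>0$, and this implies the lower bound in \eqref{law} for large $t$. \qed

\begin{thebibliography}{99}

\bibitem{AS} M. J. Andrews, D. B. Spalding. A simple experiment to investigate two-dimensional mixing by Rayleigh-Taylor instability. \emph{Phys. Fluids A} 2 (1990), 922--927.

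\bibitem{Bi} G. Birkhoff. Taylor instability and laminar mixing. Los Alamos report LA-1862, 1954.

\bibitem{CO} R. Caflisch, O. Orellana. Long time existence for a slightly perturbed vortex sheet. \emph{Comm. Pure Appl. Math.} 39 (1986), 807--838.

\bibitem{CSV} T. Crin-Barat, S. \v{S}kondri\'c, A. Violini. Relative energy method for weak-strong uniqueness of the inhomogeneous Navier-Stokes equations. arXiv:2404.12858.

\bibitem{Di} G. Dimonte. Dependence of turbulent Rayleigh-Taylor instability on initial perturbations. \emph{Phys. Rev. E} 69 (2004), 056305.

\bibitem{DR} J. Duchon, R. Robert. Global vortex sheet solutions of Euler equations in the plane. \emph{J. Differential Equations} 73 (1988), 215--224.

\bibitem{GK} B. Gebhard, J. Kolumb\'an. The Rayleigh-Taylor instability with local energy dissipation. arXiv:2505.03278.

\bibitem{GKS} B. Gebhard, J. Kolumb\'an, L. Sz\'ekelyhidi Jr. A new approach to the Rayleigh-Taylor instability. \emph{Arch. Ration. Mech. Anal.} 241 (2021), 1243--1280.

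\bibitem{Gr} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.

\bibitem{GN} E. Grenier, T. Nguyen. $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE} 5 (2019), article 18.

\bibitem{GT} Y. Guo, I. Tice. Linear Rayleigh-Taylor instability for viscous, compressible fluids. \emph{SIAM J. Math. Anal.} 42 (2010), 1688--1720.

\bibitem{HG} H. J. Hwang, Y. Guo. On the dynamical Rayleigh-Taylor instability. \emph{Arch. Ration. Mech. Anal.} 167 (2003), 235--253.

\bibitem{JTW} J. Jang, I. Tice, Y. Wang. The compressible viscous surface-internal wave problem: nonlinear Rayleigh-Taylor instability. \emph{Arch. Ration. Mech. Anal.} 221 (2016), 215--272.

\bibitem{KMW} K. Kalinin, G. Menon, B. Wu. Scale invariant bounds for mixing in the Rayleigh-Taylor instability. arXiv:2303.01889.

\bibitem{Le} D. J. Lewis. The instability of liquid surfaces when accelerated in a direction perpendicular to their planes. II. \emph{Proc. Roy. Soc. London A} 202 (1950), 81--96.

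\bibitem{PZZ} M. Paicu, P. Zhang, Z. Zhang. Global unique solvability of inhomogeneous Navier-Stokes equations with bounded density. \emph{Comm. Partial Differential Equations} 38 (2013), 1208--1234.

\bibitem{PS} J. Pr\"uss, G. Simonett. On the Rayleigh-Taylor instability for the two-phase Navier-Stokes equations. \emph{Indiana Univ. Math. J.} 59 (2010), 1853--1871.

\bibitem{SC} M. Sammartino, R. Caflisch. Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192 (1998), 433--491.

\bibitem{Sh} D. H. Sharp. An overview of Rayleigh-Taylor instability. \emph{Physica D} 12 (1984), 3--18.

\bibitem{SS} C. Sulem, P.-L. Sulem. Finite time analyticity for the two- and three-dimensional Rayleigh-Taylor instability. \emph{Trans. Amer. Math. Soc.} 287 (1985), 127--160.

\bibitem{WT} Y. Wang, I. Tice. The viscous surface-internal wave problem: nonlinear Rayleigh-Taylor instability. \emph{Comm. Partial Differential Equations} 37 (2012), 1967--2028.

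\bibitem{Yo} D. L. Youngs. Numerical simulation of turbulent mixing by Rayleigh-Taylor instability. \emph{Physica D} 12 (1984), 32--44.

\end{thebibliography}

\end{document}
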